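\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\NP}{\mathsf{NP}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{center}
{\LARGE Morita reduction of commuting Hamiltonians}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the commuting local Hamiltonian problem on a two-dimensional lattice is in $\NP$, for particles of any dimension and terms of any rank. The proof carries a principle of the boundary-bulk relation over to the lattice: a boundary may be replaced by a Morita equivalent one without disturbing the bulk. We show that a local replacement of this kind reduces the hidden dimension of a boundary from $N$ to $O(\sqrt N)$. A boundary can therefore be moved across the whole lattice while its size stays bounded. It also follows that every commuting Hamiltonian on the lattice has an orthonormal eigenbasis of states prepared by local circuits of linear size.
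\end{abstract}

\tableofcontents

\section{Introduction}

Bravyi and Vyalyi \cite{bv} asked whether the ground energy of a local Hamiltonian with commuting terms always has a short classical certificate, and proved that it does when every term acts on two particles. More precisely, if two commuting terms $L$ and $R$ overlap in a set $X$ of particles, then the Hilbert space of $X$ decomposes as
\begin{equation}\label{eq:bv}
\CH_X=\bigoplus_\nu \ell_\nu\otimes r_\nu ,
\end{equation}
where $L$ acts only on the factors $\ell_\nu$ and $R$ only on the factors $r_\nu$. For two-body terms, a choice of one summand for each particle cuts the system into independent pieces.

This argument fails on a two-dimensional lattice, where the other terms touching $X$ mix the summands. The failure is essential, since commuting terms can have topologically ordered ground states. Aharonov and Eldar \cite{ae} treated three-body terms on qubits and, on nearly Euclidean graphs, on qutrits. For plaquette terms on the square lattice, membership in $\NP$ was proved by Schuch \cite{schuch} for qubits, and by Irani and Jiang \cite{ij} for qutrits and for terms that are tensor products of one-site operators. Aharonov, Kenneth and Vigdorovich \cite{akv} treated qubits on surfaces. Bostanci and Hwang \cite{bh} allowed any particle dimension, provided that the Hamiltonian terms have rank one. Hastings \cite{hastings} showed that the general lattice case would follow from the existence of certain matrix product operators, and obtained partial results on their existence. To our knowledge, the problem for general terms has remained open for every particle dimension $d\ge4$.

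\smallskip
We borrow a principle from the work of Kong, Yuan and Zheng \cite{kyz} on the boundary-bulk relation. Extending \cite{dkr}, they showed that the center of an algebra in a tensor category is functorial, by proving the fusion formula
\begin{equation}\label{eq:kyz}
[x,x']\otimes_{Z(M)}[y,y']\ \simeq\ [x\otimes_M y,\ x'\otimes_M y']
\end{equation}
for internal homs \cite[Theorem 4.5]{kyz}. Thus the pieces of a boundary interact through a center, and they matter only up to Morita equivalence. This Morita invariance suggests a way to certify a lattice model. One absorbs the lattice into a boundary, strip by strip, and after each strip one replaces the boundary by a smaller equivalent one.

A general commuting Hamiltonian does not come with a fusion category, so no classification of boundaries is available to bound their size. We obtain the bound from a new estimate. Suppose that two adjacent boundary terms share a hidden particle of dimension $N$. In every summand of \eqref{eq:bv}, one of the two factors has dimension $O(\sqrt N)$. We show that the term acting on the \emph{other} factor can be moved, within its equivalence class, so that the hidden particle is confined to a subspace of dimension
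\begin{equation}\label{eq:key}
N'\le d^{3/2}\sqrt N .
\end{equation}
The bulk terms are not changed (see Theorem \ref{thm:reduction}). Absorbing a strip multiplies $N$ by a constant, so the hidden dimension stays bounded for lattices of any size.

We deduce that \emph{the commuting local Hamiltonian problem on the square lattice is in $\NP$ for all particle dimensions} (see Theorem \ref{thm:np}). No assumption is made on the ranks of the terms, on translation invariance or on topological order. The result covers all finite-range interactions, open and periodic boundary conditions, and slabs of logarithmic thickness. The same construction gives an orthonormal eigenbasis of states prepared by local circuits of linear size (see Corollary \ref{cor:circuit}).

Besides \eqref{eq:bv} and Morita invariance, we use two ideas from earlier work. Compressing a local operator by the nearby projections is a standard device for commuting codes \cite{hp,jnpw}. Letting the prover guide a sequence of simplifications of the Hamiltonian appears in \cite{ij,bh}.

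\smallskip
The paper is organized as follows. Section \ref{sec:elements} fixes the setting and recalls the fusion formula. Section \ref{sec:centers} expresses a ground space as a relative tensor product and explains how a term can be moved. Section \ref{sec:reduction} proves the key estimate \eqref{eq:key} and the main theorems. Section \ref{sec:physics} discusses their physical meaning and their limits. Appendix \ref{sec:precision} deals with finite precision.

\section{Elements of commuting Hamiltonians}\label{sec:elements}

Throughout, Hilbert spaces are finite-dimensional and projections are orthogonal.

\subsection{Commuting systems}

A \emph{register} is a label $a$ carrying a nonzero Hilbert space $\CH_a$. For a set $S$ of registers, put $\CH_S=\bigotimes_{a\in S}\CH_a$. An operator with \emph{support} $S$ is an operator on $\CH_S$, extended by the identity. Supports are specified as part of the data and need not be minimal.

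\begin{defn}
A \emph{commuting system} $\CS$ is a finite set of registers together with a finite family of mutually commuting projections with given supports, called its \emph{terms}. Its \emph{ground space} $G(\CS)$ is the range of the product of the terms.
\end{defn}

One-dimensional registers and identity terms have no effect, and we allow ourselves to add infinitely many of them.

\subsection{The problem on a lattice}

The \emph{sites} are the points $(s,t)$ with $0\le s\le m$ and $0\le t\le n$. Each is a register of dimension at most $d$, where $d\ge2$. For $1\le s\le m$ and $1\le t\le n$, the \emph{plaquette} $p=(s,t)$ is the set of sites $\{s-1,s\}\times\{t-1,t\}$.

\begin{defn}\label{def:problem}
An instance of the \emph{two-dimensional commuting local Hamiltonian problem} consists of two rational numbers $\alpha<\beta$ and of mutually commuting self-adjoint matrices $h_p\in\End(\CH_p)$ with $\|h_p\|\le1$, one for each plaquette. Let $\lambda(H)$ be the least eigenvalue of $H=\sum_ph_p$. The task is to decide whether $\lambda(H)\le\alpha$ (a yes-instance) or $\lambda(H)\ge\beta$, given that one of these holds.
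\end{defn}

The matrices are listed in full, so $d$ may grow with the input. Their entries may be Gaussian rationals or algebraic numbers. We only need that they can be computed to $b$ bits in time polynomial in $b$ and in the input length. The numbers $\alpha,\beta$ are written in binary, so $\beta-\alpha$ may be exponentially small.

Deciding whether commuting plaquette projections $P_p$ have a nonzero ground space is the special case $h_p=1-P_p$, $\alpha=0$, $\beta=1$.

\subsection{Fusion over the center}

We recall the vector space case of \eqref{eq:kyz}.

\begin{thm}[{\cite{dkr}, \cite[Theorem 4.5]{kyz}}]\label{thm:fusion}
Let $A$ be a finite-dimensional C$^*$-algebra with center $Z(A)$. For finite-dimensional right $A$-modules $y,y'$ and left $A$-modules $x,x'$, the map $f\otimes g\mapsto f\otimes_Ag$ is an isomorphism
$$
\Hom_A(y,y')\otimes_{Z(A)}\Hom_A(x,x')\ \simeq\ \Hom_{Z(A)}(y\otimes_Ax,\ y'\otimes_Ax').
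$$
\end{thm}

For simple $A$, this is \eqref{eq:kyz} with all categories equal to the category of vector spaces. The general case follows by summing over the blocks of $A$.

\section{Centers of a commuting system}\label{sec:centers}

\subsection{Interaction algebras}

Let $S$ be a set of registers with complement $S^c$. The \emph{interaction algebra} on $S$ of a family of terms is the unital subalgebra $A\subset\End(\CH_S)$ generated by the operators $(\mathrm{id}\otimes\varphi)(T)$. Here $T$ runs over the family and $\varphi$ over the linear functionals on $\End(\CH_{S^c})$.

The algebra $A$ is closed under adjoints, and every $T$ in the family lies in $A\otimes\End(\CH_{S^c})$. The commutant $A'\subset\End(\CH_S)$ consists exactly of the operators with support $S$ that commute with every $T$ in the family.

\begin{lem}[\cite{bv}]\label{lem:bv}
Let $L,R$ be commuting projections and $X=\supp L\cap\supp R$. There is an orthogonal decomposition \eqref{eq:bv} such that $L$ commutes with $\bigoplus_\nu 1\otimes\End(r_\nu)$ and $R$ commutes with $\bigoplus_\nu\End(\ell_\nu)\otimes1$.
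\end{lem}

\begin{proof}
Write $L=\sum_iL^i\otimes u_i$ and $R=\sum_jR^j\otimes v_j$ with $L^i,R^j\in\End(\CH_X)$. Here the $u_i$ are linearly independent operators on $\supp L\setminus X$, and the $v_j$ are linearly independent operators on $\supp R\setminus X$. These two sets are disjoint, so
$$0=[L,R]=\sum_{i,j}[L^i,R^j]\otimes u_i\otimes v_j$$
gives $[L^i,R^j]=0$ for all $i,j$. Choose \eqref{eq:bv} so that the interaction algebra of $L$ on $X$ is $\bigoplus_\nu\End(\ell_\nu)\otimes1$. The interaction algebra of $R$ lies in its commutant.
\end{proof}

\subsection{Ground spaces as relative tensor products}\label{sec:relative}

Fix a term $R$ of a commuting system $\CS$ and a set of registers $S\supset\supp R$. Let $A$ be the interaction algebra on $S$ of all the \emph{other} terms, and let $\Pi\in A\otimes\End(\CH_{S^c})$ be their product.

For a projection $Q\in A'$, let $\CS[Q]$ be the commuting system obtained by replacing $R$ with $Q$. Define a left and a right $A$-module by
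$$x_Q=Q\CH_S,\qquad y=\Pi\,(A\otimes\CH_{S^c}),$$
where $A$ acts on itself by multiplication.

\begin{prop}\label{prop:relative}
There is an isomorphism $G(\CS[Q])\simeq y\otimes_Ax_Q$. Under it, an operator $u\in A'$ mapping $x_Q$ into $x_{Q'}$ acts as $\mathrm{id}_y\otimes_Au$.
\end{prop}

\begin{proof}
We have $(A\otimes\CH_{S^c})\otimes_Ax_Q\simeq x_Q\otimes\CH_{S^c}$, naturally in the module $x_Q$. The idempotent $\Pi$ acts compatibly on both sides. Its images are $y\otimes_Ax_Q$ and $G(\CS[Q])$.
\end{proof}

By Theorem \ref{thm:fusion}, the algebra $QA'Q=\End_A(x_Q)$ is therefore coupled to the rest of the system only through $Z(A)$. The rest of the system sees the isomorphism class of $x_Q$, but not its position inside $\CH_S$. We use this freedom as follows.

\begin{cor}\label{cor:move}
Let $Q_0,Q_1,\dots,Q_q\in A'$ be projections with $Q_0\le Q_1\vee\dots\vee Q_q$. There are projections $\tilde R_j\in A'$ and unitaries $U_j\in A'$ such that each $\tilde R_j$ is dominated by one of $Q_1,\dots,Q_q$, and
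$$
Q_0=\sum_jU_j\tilde R_jU_j^\dagger,\qquad
G(\CS[Q_0])=\bigoplus_jU_j\,G(\CS[\tilde R_j]).
$$
Both sums are orthogonal.
\end{cor}

\begin{proof}
Write $x_{Q_0}$ as an orthogonal sum of simple submodules $x^j$. By hypothesis, $Q_kx^j\ne0$ for some $k\ge1$. Then $Q_kx^j$ is a submodule of $x_{Q_k}$ isomorphic to $x^j$. Let $\tilde R_j$ be the projection onto it.

Two projections of $A'$ whose ranges are isomorphic $A$-modules have the same rank in every block of $A'$. They are therefore conjugate by a unitary of $A'$. This gives $U_j$ and the first formula. The second follows from Proposition \ref{prop:relative}, or directly by multiplying the first by $\Pi$.
\end{proof}

\section{Morita reduction}\label{sec:reduction}

\subsection{The estimate for a hidden register}

Let $L,R$ be two terms of a commuting system $\CS$. We call the remaining terms the \emph{outer terms}. Suppose that
$$\supp L\cap\supp R=\{a\}\sqcup w,$$
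where $w$ is a set of registers and the register $a$ lies in the support of no outer term. Let $W$ be the union of $w$ and of the supports of the outer terms that meet $w$. Note that $a\notin W$.

This subsection is devoted to the following theorem.

\begin{thm}\label{thm:reduction}
There are finitely many commuting systems $\CS_j$, and isometries $V_j$ from the Hilbert space of $\CS_j$ to that of $\CS$, with the following properties.

$(1)$ The system $\CS_j$ is obtained from $\CS$ by replacing $L,R$ with terms $L_j,R_j$, supported on $\supp L\cup W$ and $\supp R\cup W$ respectively, and by replacing $\CH_a$ with a subspace $\CH_{a,j}$ such that
$$\dim\CH_{a,j}\le(\dim\CH_a)^{1/2}(\dim\CH_w)^{3/2}.$$

$(2)$ The isometry $V_j$ acts only on $\supp L\cup\supp R\cup W$. It satisfies $TV_j=V_jT$ for every outer term $T$, and
$$V_j^\dagger(1-L)V_j\le1-L_j,\qquad V_j^\dagger(1-R)V_j\le1-R_j .$$

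$(3)$ There is an orthogonal decomposition $G(\CS)=\bigoplus_jV_jG(\CS_j)$.
\end{thm}

Put $X=\{a\}\sqcup w$. Let $F$ be the product of the outer terms that meet $w$. It is a projection with support $W$. For a projection $e$ on $\CH_X$, let $\hat e$ be the projection onto the range of the positive operator $FeF$. It has support $\{a\}\cup W$.

\begin{lem}\label{lem:hat}
$(1)$ The projection $\hat e$ commutes with every outer term. It commutes with $L$ if $e$ does, and with $R$ if $e$ does.

$(2)$ If $e=\sum_ke_k$ is a sum of projections, then $\hat e=\bigvee_k\hat e_k$.

$(3)$ There is a subspace $\CH_a^e\subset\CH_a$ of dimension at most $\rank(e)\dim\CH_w$ such that the range of $\hat e$ lies in $\CH_a^e\otimes\CH_W$. Here the rank is taken on $\CH_X$.
\end{lem}

\begin{proof}
(1) An outer term $T$ that meets $w$ satisfies $TF=FT=F$, so it commutes with $FeF$. Any other outer term is supported away from $X$, so it commutes with $e$ as well as with $F$. The terms $L$ and $R$ commute with $F$. Finally, an operator commuting with $FeF$ commutes with its range projection.

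(2) The range of a sum of positive operators is the sum of their ranges.

(3) Let $\CH_a^e$ be spanned by the contractions of a basis of $e\CH_X$ with a basis of $\CH_w$. Then $e\CH_X\subset\CH_a^e\otimes\CH_w$. Since $F$ does not act on $a$, it preserves $\CH_a^e\otimes\CH_W$.
\end{proof}

\begin{lem}\label{lem:small}
There is a projection $z$ on $\CH_X$, commuting with both $L$ and $R$, such that
$$z=\sum_ke_k,\qquad 1-z=\sum_kf_k .$$
Here the $e_k$ are projections commuting with $L$, the $f_k$ are projections commuting with $R$, and all of them are nonzero of rank at most $(\dim\CH_X)^{1/2}$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:bv}. Let $z$ be the projection onto the sum of those $\ell_\nu\otimes r_\nu$ for which $\dim\ell_\nu\le\dim r_\nu$. On each of these summands, take the projections $1\otimes|v\rangle\langle v|$, with $v$ in an orthonormal basis of $r_\nu$. On each remaining summand, take the projections $|u\rangle\langle u|\otimes1$, with $u$ in an orthonormal basis of $\ell_\nu$. In either case the rank is $\min(\dim\ell_\nu,\dim r_\nu)\le(\dim\CH_X)^{1/2}$.
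\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
By Lemma \ref{lem:hat}(1), the projection $\hat z$ commutes with all terms. Hence
$$G(\CS)=\hat z\,G(\CS)\oplus(1-\hat z)\,G(\CS).$$
We treat the two summands separately.

\smallskip
For the first summand, use the notation of Section \ref{sec:relative} for the term $R$ and the set $S=\supp R\cup W$. The projections $Q_0=R\hat z$ and $Q_k=\hat e_k$ have support $S$. They commute with $L$ and with all outer terms, so they belong to $A'$. We have $G(\CS[Q_0])=\hat z\,G(\CS)$, and $Q_0\le\bigvee_kQ_k$ by Lemma \ref{lem:hat}(2). Corollary \ref{cor:move} gives
\begin{equation}\label{eq:first}
\hat z\,G(\CS)=\bigoplus_jU_j\,G(\CS[\tilde R_j]),\qquad U_j\tilde R_jU_j^\dagger\le R .
\end{equation}

Fix $j$, and choose $k$ with $\tilde R_j\le\hat e_k$. Put $\tilde L_j=L\hat e_k$. This is a projection with support $\supp L\cup W$. It commutes with $\tilde R_j$ and with the outer terms, and $\tilde L_j\tilde R_j=L\tilde R_j$. So replacing $L$ by $\tilde L_j$ in $\CS[\tilde R_j]$ gives a commuting system with the same ground space.

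Put $\CH_{a,j}=\CH_a^{e_k}$. By Lemmas \ref{lem:hat}(3) and \ref{lem:small},
$$\dim\CH_{a,j}\le(\dim\CH_a\dim\CH_w)^{1/2}\dim\CH_w .$$
Both $\tilde L_j$ and $\tilde R_j$ are dominated by $\hat e_k$, hence by the projection onto $\CH_{a,j}$. The outer terms do not act on $a$. We may therefore restrict the whole system to $\CH_{a,j}$ without changing its ground space. Call the result $\CS_j$, with terms $L_j,R_j$. This proves (1).

Let $\iota_j$ be the inclusion of Hilbert spaces induced by $\CH_{a,j}\subset\CH_a$, and put $V_j=U_j\iota_j$. Since $U_j\in A'$, it commutes with $L$ and with the outer terms. Thus $V_j$ intertwines the outer terms, and $(1-L)V_jL_j=0$. By \eqref{eq:first}, also $(1-R)V_jR_j=0$. A positive contraction that vanishes on the range of a projection $P$ is at most $1-P$. This proves (2), and \eqref{eq:first} is the required decomposition of the first summand.

\smallskip
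For the second summand, observe that $F=FzF+F(1-z)F$, and that $FzF$ vanishes on the range of $1-\hat z$. So $F(1-z)F$ is the identity on the range of the projection $F(1-\hat z)$. It follows that
$$LF(1-\hat z)\le\widehat{1-z}=\bigvee_k\hat f_k .$$
Replacing $L$ by $LF(1-\hat z)$ in $\CS$ gives the ground space $(1-\hat z)G(\CS)$. Now repeat the preceding argument with $L$ and $R$ interchanged, taking $Q_0=LF(1-\hat z)$ and $Q_k=\hat f_k$. The two families of systems together satisfy (3).
\end{proof}

\subsection{Moving the boundary}\label{sec:sweep}

Let $P_{s,t}$ be commuting projections on the plaquettes of the lattice. Extend the lattice to $\Zb\times\Zb_{\ge0}$ by one-dimensional sites and identity plaquette terms.

\begin{defn}
A \emph{boundary at height $t$} is a commuting system of the following form.
\begin{itemize}
\item Its registers are the sites $(s,t')$ with $t'\ge t$, together with \emph{hidden registers} $a_i$ for $i\in\Zb$.
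\item Its terms are the given projections $P_{s,t'}$ with $t'>t$, together with projections $T_i$ for $i\in\Zb$, where
$$\supp T_i=\{a_{i-1},a_i\}\cup\{(s,t):3i-3\le s\le3i\}.$$
\end{itemize}
Put $M=\lceil m/3\rceil$. We require that $\CH_{a_i}=\Cb$ unless $0\le i\le M$, and that $T_i=1$ unless $0\le i\le M+1$. The \emph{size} of the boundary is $\max_i\dim\CH_{a_i}$.
\end{defn}

The original system is a boundary at height $0$ of size $1$, with all $T_i=1$. We will change a system by three kinds of \emph{moves}:
\begin{itemize}
\item[(a)] passing from $\CS$ to one of the systems $\CS_j$ of Theorem \ref{thm:reduction};
\item[(b)] replacing several terms by their product;
\item[(c)] regarding several registers as a single register.
\end{itemize}
Each move comes with an isometry from the new Hilbert space to the old one. It is $V_j$ for (a), and the identity for (b) and (c). Moves (b) and (c) do not change the ground space.

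\begin{prop}\label{prop:round}
Let $\CS$ be a boundary at height $t$ of size at most $N$. Suppose that the sites in rows $t$ and $t+1$ have dimension at most $d_0$. Then $G(\CS)$ is an orthogonal sum of isometric images of ground spaces of boundaries at height $t+2$ of size at most $d_0^{15/2}N^{1/2}$.

Each of these boundaries is reached from $\CS$ by $O(m)$ moves. Each move involves a bounded number of terms and registers.
\end{prop}

\begin{proof}
Put
$$W_i=\{3i-1,3i,3i+1\}\times\{t,t+1\}.$$
These sets partition rows $t$ and $t+1$. We apply Theorem \ref{thm:reduction} once for each $0\le i\le M$, in any order, with
$$L=T_i,\qquad R=T_{i+1},\qquad a=a_i,\qquad w=\{(3i,t)\}.$$

We check the hypotheses. Suppose that each earlier application, at an index $i'\ne i$, has added $W_{i'}$ to the supports of $T_{i'}$ and $T_{i'+1}$. Then the sites in $\supp T_i$ lie in columns at most $3i$, and those in $\supp T_{i+1}$ lie in columns at least $3i$. The only such site in column $3i$ is $(3i,t)$. So the two supports meet exactly in $\{a_i,(3i,t)\}$.

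No other term acts on $a_i$. The only outer terms meeting $w$ are $P_{3i,t+1}$ and $P_{3i+1,t+1}$. Hence the theorem applies with $W=W_i$, and it enlarges the supports as supposed.

After these moves, every $a_i$ has dimension at most $d_0^{3/2}N^{1/2}$, and
$$\supp T_i\subset\{a_{i-1},a_i\}\cup W_{i-1}\cup W_i .$$
Next, multiply $T_i$ by the six terms $P_{s,t'}$ with $3i-2\le s\le3i$ and $t'\in\{t+1,t+2\}$. The product is supported on
$$\{a_{i-1},a_i\}\cup W_{i-1}\cup W_i\cup\{(s,t+2):3i-3\le s\le3i\}.$$
The plaquette terms that remain act only on rows $t+2$ and above. Finally, regard $\{a_i\}\cup W_i$ as the new hidden register $a_i$. Its dimension is at most $d_0^6\cdot d_0^{3/2}N^{1/2}$.

The result is a boundary at height $t+2$. Only $O(m)$ of these moves are nontrivial. The decomposition of $G(\CS)$ follows from Theorem \ref{thm:reduction}(3), applied at each move of type (a).
\end{proof}

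\begin{thm}\label{thm:sweep}
The ground space of the projections $P_p$ has an orthonormal basis whose members have the form $V^{(1)}V^{(2)}\cdots V^{(\tau)}(1)$. Here the $V^{(k)}$ are the isometries of a sequence of $\tau=O(m(n+\log d))$ moves, depending on the basis vector, such that:

$(1)$ the sequence ends at a system whose Hilbert space is $\Cb$ and whose terms all equal $1$;

$(2)$ every move involves a bounded number of terms and registers, and every register that occurs has dimension at most $d^{15}$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:round} at the heights $t=0,2,4,\dots$, with $d_0=d$. Since $d^{15/2}(d^{15})^{1/2}=d^{15}$, the size never exceeds $d^{15}$.

Once $t>n$, all remaining sites are one-dimensional and we may take $d_0=1$. Each further round then replaces the size by at most its square root. After $O(\log d)$ such rounds the size is less than $2$, so all registers are one-dimensional.

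At this point every term is $0$ or $1$, and the ground space is $0$ or $\Cb$. The branches with ground space $\Cb$ give the basis.
\end{proof}

\subsection{Classical certificates}

We now turn one branch of Theorem \ref{thm:sweep} into an upper bound on the energy that can be checked locally.

A \emph{local sum} $K$ is a finite family of self-adjoint operators with given supports on a set of registers. We write $\sum K$ for the sum of its members and $\lambda(K)$ for the least eigenvalue of $\sum K$.

\begin{defn}
An \emph{$\epsilon$-step} from a local sum $K$ to a local sum $K'$ consists of:
\begin{itemize}
\item sets $B$ and $B'$ of registers of $K$ and $K'$, the remaining registers being the same;
\item subfamilies $J\subset K$ and $J'\subset K'$ such that $K\setminus J=K'\setminus J'$, with no member of this common family meeting $B$ or $B'$;
\item an isometry $V:\CH_{B'}\to\CH_B$ such that
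\begin{equation}\label{eq:step}
V^\dagger\Big(\sum J\Big)V\le\sum J'+\epsilon .
\end{equation}
\end{itemize}
The inequality involves only $B$, $B'$ and the supports of the members of $J$ and $J'$. The \emph{width} of the step is the product of the dimensions of these registers.
\end{defn}

\begin{lem}\label{lem:step}
If there is an $\epsilon$-step from $K$ to $K'$, then $\lambda(K)\le\lambda(K')+\epsilon$.
\end{lem}

\begin{proof}
The members outside $J$ are intertwined by $V$, so $V^\dagger(\sum K)V\le\sum K'+\epsilon$. Evaluate this on a lowest eigenvector of $\sum K'$.
\end{proof}

\begin{prop}\label{prop:certificate}
Let $H=\sum_ph_p$ be as in Definition \ref{def:problem}. There is a sequence of $O(m(n+\log d))$ $0$-steps from $(h_p)_p$ to a local sum on one-dimensional registers. The nonzero members of the final sum are at most $mn$ scalars, which add up to $\lambda(H)$.

Every step has width $d^{O(1)}$ and $|J|,|J'|=O(1)$. Every member that occurs has norm at most $2mn$.
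\end{prop}

\begin{proof}
Choose a joint eigenvector of the $h_p$ with energy $\lambda(H)$. Let $\lambda_p$ be its eigenvalue for $h_p$, and let $P_p$ be the corresponding spectral projection of $h_p$. The $P_p$ commute, their ground space is nonzero, and
$$h_p\le\lambda_p+2(1-P_p).$$
In the first $mn$ steps, replace each $h_p$ by the two members $\lambda_p$, with empty support, and $2(1-P_p)$.

Now follow the sequence of moves of one basis vector in Theorem \ref{thm:sweep}. To each system on the way we attach the local sum consisting of the scalars $\lambda_p$ and the operators $c_T(1-T)$, where $T$ runs over the terms. The weights $c_T$ are defined as follows. Initially the original plaquette terms have weight $2$, and all other terms have weight $0$. In moves (a) and (c), the weights are retained. In move (b), the product receives the sum of the weights of its factors. The total weight is always $2mn$.

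Each move gives a $0$-step. For (a), take $B=\supp L\cup\supp R\cup W$, and let $J$ consist of all members meeting $B$. Then \eqref{eq:step} follows from Theorem \ref{thm:reduction}(2). For (b), take $B=B'=\emptyset$ and use
$$\sum_Tc_T(1-T)\le\Big(\sum_Tc_T\Big)\Big(1-\prod_TT\Big).$$
For (c), the inequality is an equality.

Throughout the construction, every support contains a bounded number of registers, and every register lies in a bounded number of supports. The bounds on the steps therefore follow from Theorem \ref{thm:sweep}(2). At the end every term equals $1$, so only the scalars $\lambda_p$ remain.
\end{proof}

\begin{thm}\label{thm:np}
The two-dimensional commuting local Hamiltonian problem is in $\NP$. This holds for every fixed $d$, and also when $d$ is part of the input.
\end{thm}

\begin{proof}
The certificate is the sequence of steps in Proposition \ref{prop:certificate}. It consists of polynomially many matrices of polynomial size. The verifier checks each step separately and compares the final value with $(\alpha+\beta)/2$. By Lemma \ref{lem:step}, the final value of any valid sequence of $0$-steps is an upper bound for $\lambda(H)$.

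The matrices have to be rounded. By the same lemma, the errors of the steps add up and are not amplified. Proposition \ref{prop:precision} shows that polynomially many bits suffice.
\end{proof}

\begin{rem}
Diagonal terms already encode $\NP$-hard tiling problems for a suitable constant $d$, so the problem is $\NP$-complete. The verifier never tests commutativity. It is used only to show that a certificate exists.
\end{rem}

\subsection{Corollaries}

\begin{cor}\label{cor:geometry}
Consider a sum of polynomially many commuting terms, each acting on a bounded number of particles, on $N$ particles of fixed dimension. Suppose that the particles are mapped to a rectangle in $\Zb^2$ of polynomial size, so that every point receives $O(\log N)$ particles and the support of every term has an image of bounded diameter. Then the ground energy problem is in $\NP$.

In particular, this holds for finite-range commuting Hamiltonians on rectangles, cylinders and tori, and on slabs of thickness $O(\log N)$.
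\end{cor}

\begin{proof}
Group the points into squares of bounded side, large enough that every term is supported on a $2\times2$ block of squares. Regard each square as one site, of dimension $N^{O(1)}$. Assign each term to a plaquette containing it, add up the terms assigned to each plaquette, and rescale. The resulting plaquette terms commute, so Theorem \ref{thm:np} applies.

A periodic direction $\Zb/l\Zb$ is folded by $s\mapsto\min(s,l-s)$. This map is at most two-to-one and does not increase distances.
\end{proof}

\begin{cor}\label{cor:circuit}
Fix $d$. Every commuting plaquette Hamiltonian on the $m\times n$ lattice has an orthonormal eigenbasis with the following property. Each of its members is prepared exactly from a product state by a geometrically local unitary circuit with $O(mn)$ gates and depth $O(\min(m,n))$. The circuit uses $O(1)$ ancillas per site and returns them to their initial state.

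Consequently, the Gibbs state at any temperature is a mixture of such states.
\end{cor}

\begin{proof}
We may assume $n\le m$. Each joint eigenspace of the $h_p$ is the ground space of commuting plaquette projections, so Theorem \ref{thm:sweep} applies to it. The construction takes $O(n)$ rounds.

Store the register $a_i$ of height $t$ in $15$ ancillas of dimension $d$, placed at the lattice site nearest to $(3i,t)$. Each site receives $O(1)$ ancillas. Sites and ancillas not currently in use are kept in a fixed state. The isometry of each move then extends to a unitary on a set of bounded diameter.

In one round, the move (a) at index $i$ acts only on $a_{i'}$ and $W_{i'}$ with $|i'-i|\le1$. If the indices are processed by residue class modulo $3$, these moves form three layers. The moves (b) need no gates, and the moves (c) form one layer. So each round has bounded depth and $O(m)$ gates. Applying the rounds in reverse order prepares the basis vector.
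\end{proof}

The order of the depth cannot be improved in general, because the states of a surface code require linear depth \cite{bhv}. Sequential circuits of this kind were previously constructed for string-net states and other explicit models, for example in \cite{sequential}.

\section{Physical meanings}\label{sec:physics}

This section is interpretative, and nothing in it is used in the proofs.

\subsection{Boundaries without a fusion category}

In a string-net model based on a fusion category $\mathcal C$, a gapped boundary is described by a $\mathcal C$-module category \cite{kk}, or equivalently by a separable algebra in $\mathcal C$ up to Morita equivalence. If strips of the model are repeatedly fused onto the boundary, the algebra grows. Its indecomposable summands, however, belong to finitely many Morita classes. The functoriality proved in \cite{kyz} says that one may pass to a small representative after each fusion, and transport the junctions along with it.

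Our construction imitates this process. The terms $T_i$ form the boundary, moves (b) and (c) fuse a strip onto it, and move (a) selects a summand and a small representative.

Categorical data of this kind can be extracted from a lattice model under hypotheses such as local topological order and Haag duality \cite{jnpw,hjjy}. An arbitrary instance of Definition \ref{def:problem} need not satisfy them. It may mix different phases, defects and classical constraints at all length scales. Estimate \eqref{eq:key} takes the place of the finiteness of Morita classes. It bounds the size of a representative without identifying the phase.

\subsection{The role of two dimensions}

The boundary of a two-dimensional system is a chain, so a hidden register is shared by only two terms, and their remaining overlap is small. This is what allows Lemma \ref{lem:small} to be combined with Lemma \ref{lem:hat}. On the boundary of a three-dimensional system, three terms meet at a hidden register and their pairwise overlaps contain further hidden registers. Theorem \ref{thm:reduction} then gives no useful bound.

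We therefore do not settle the problem in three dimensions or on general interaction graphs. We also do not treat surfaces that admit no map as in Corollary \ref{cor:geometry}. For such surfaces, the results of \cite{akv,bh} are not contained in ours.

\appendix

\section{Finite precision}\label{sec:precision}

Let $\tau_0$ be the bound on the number of steps in Proposition \ref{prop:certificate}, and let $q$ be the bound on $|J|$ and $|J'|$. Put $\mu=q(2mn+1)$. Let $\delta<1/3$ be the largest power of $1/2$ such that
\begin{equation}\label{eq:delta}
(mn+14\tau_0\mu)\,\delta<(\beta-\alpha)/2 .
\end{equation}
Then $\log(1/\delta)$ is polynomial in the input length.

The verifier computes self-adjoint matrices $\tilde h_p$ over $\mathbb Q(i)$ with $\|\tilde h_p-h_p\|\le\delta$. A \emph{rounded certificate} is a sequence of at most $\tau_0$ steps starting from $(\tilde h_p)_p$. Its matrices have entries in $\mathbb Q(i)$, and its widths and the sizes of its subfamilies obey the bounds of Proposition \ref{prop:certificate}. In each step, the requirements that $V$ be an isometry and satisfy \eqref{eq:step} are replaced by
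\begin{equation}\label{eq:rounded}
\Big\|\sum J\Big\|\le\mu,\qquad
\|V^\dagger V-1\|\le3\delta,\qquad
V^\dagger\Big(\sum J\Big)V\le\sum J'+5\mu\delta .
\end{equation}
The verifier accepts if these conditions hold, all final registers are one-dimensional, and the final sum is at most $(\alpha+\beta)/2$.

Each condition in \eqref{eq:rounded} amounts to the positivity of self-adjoint matrices over $\mathbb Q(i)$ of polynomial size. This can be decided in polynomial time from their characteristic polynomials.

\begin{prop}\label{prop:precision}
$(1)$ If $\lambda(H)\le\alpha$, then some rounded certificate of polynomial length is accepted.

$(2)$ If some rounded certificate is accepted, then $\lambda(H)<\beta$.
\end{prop}

\begin{proof}
(1) Take the sequence of Proposition \ref{prop:certificate}. Replace $h_p$ by $\tilde h_p$. Round every other member, and every isometry, once and to within $\delta$ in operator norm. Keep the members self-adjoint and keep zero members equal to zero.

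The first condition in \eqref{eq:rounded} is clear, and the second holds because $2\delta+\delta^2\le3\delta$. Rounding $V$ changes the left side of \eqref{eq:step} by at most $3\mu\delta$. Rounding $J$ and $J'$ changes the two sides by at most $q\delta\le\mu\delta$ each. This gives the third condition. The final sum is at most $\lambda(H)+mn\delta$, which is at most $(\alpha+\beta)/2$ by \eqref{eq:delta}.

(2) Since $3\delta<1$, each $V$ is injective. The isometry $V_0$ in its polar decomposition satisfies $\|V-V_0\|\le3\delta$. Replacing $V$ by $V_0$ changes $V^\dagger(\sum J)V$ by at most $\mu(6\delta+9\delta^2)\le9\mu\delta$. So every step yields a $14\mu\delta$-step with isometry $V_0$. By Lemma \ref{lem:step} and \eqref{eq:delta},
$$\lambda(H)\le\frac{\alpha+\beta}2+14\tau_0\mu\delta+mn\delta<\beta .\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{ae} D. Aharonov, L. Eldar, \emph{On the complexity of commuting local Hamiltonians, and tight conditions for topological order in such systems}, FOCS 2011.

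\bibitem{akv} D. Aharonov, O. Kenneth, I. Vigdorovich, \emph{On the complexity of two dimensional commuting local Hamiltonians}, TQC 2018, arXiv:1803.02213.

\bibitem{bh} J. Bostanci, Y. Hwang, \emph{Commuting local Hamiltonians beyond 2D}, arXiv:2410.10495.

\bibitem{bhv} S. Bravyi, M. B. Hastings, F. Verstraete, \emph{Lieb--Robinson bounds and the generation of correlations and topological quantum order}, Phys. Rev. Lett. 97 (2006), 050401.

\bibitem{bv} S. Bravyi, M. Vyalyi, \emph{Commutative version of the local Hamiltonian problem and common eigenspace problem}, Quantum Inf. Comput. 5 (2005), 187--215.

\bibitem{sequential} X. Chen, A. Dua, M. Hermele, D. T. Stephen, N. Tantivasadakarn, R. Vanhove, J.-Y. Zhao, \emph{Sequential quantum circuits as maps between gapped phases}, Phys. Rev. B 109 (2024), 075116.

\bibitem{dkr} A. Davydov, L. Kong, I. Runkel, \emph{Functoriality of the center of an algebra}, Adv. Math. 285 (2015), 811--876.

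\bibitem{hp} J. Haah, J. Preskill, \emph{Logical-operator tradeoff for local quantum codes}, Phys. Rev. A 86 (2012), 032308.

\bibitem{hastings} M. B. Hastings, \emph{Matrix product operators and central elements: classical description of a quantum state}, Geom. Topol. Monogr. 18 (2012), 115--160.

\bibitem{hjjy} L. Hataishi, D. Jaklitsch, C. Jones, M. Yamashita, \emph{On the structure of DHR bimodules of abstract spin chains}, arXiv:2504.06094.

\bibitem{ij} S. Irani, J. Jiang, \emph{Commuting local Hamiltonian problem on 2D beyond qubits}, arXiv:2309.04910.

\bibitem{jnpw} C. Jones, P. Naaijkens, D. Penneys, D. Wallick, \emph{Local topological order and boundary algebras}, arXiv:2307.12552.

\bibitem{kk} A. Kitaev, L. Kong, \emph{Models for gapped boundaries and domain walls}, Commun. Math. Phys. 313 (2012), 351--373.

\bibitem{kyz} L. Kong, W. Yuan, H. Zheng, \emph{Pointed Drinfeld center functor}, arXiv:1912.13168.

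\bibitem{schuch} N. Schuch, \emph{Complexity of commuting Hamiltonians on a square lattice of qubits}, Quantum Inf. Comput. 11 (2011), 901--912.

\end{thebibliography}

\end{document}
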